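# The Kodaira dimension of moduli spaces of (1,t)-polarized abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gritsenko and Hulek proved that the moduli space of (1,3)-polarized abelian surfaces has a Calabi–Yau model at level 2 and is of general type at level 3. We determine the Kodaira dimension for every polarization (1,t) and every level n ≥ 2. Without level structure we determine it for all but sixteen values of t. We obtain the complete lists of uniruled cases and of Calabi–Yau cases. There are eighteen Calabi–Yau cases, including the Barth–Nieto case.

## 1. Introduction

Let $\mathcal A_t(n)$ be the moduli space of (1,t)-polarized abelian surfaces with a full level n structure, and put $\mathcal A_t=\mathcal A_t(1)$. The invariants $\kappa$, $p_g$ and $P_m$ refer to a smooth projective model.

**Previous results.**

- $\mathcal A_3(2)$ has a smooth Calabi–Yau model [BN, GH1], and $\mathcal A_3(3)$ is of general type [GH1].
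- Hulek [H] proved that $\mathcal A_t(n)$ is of general type if $n\ge4$ and $\gcd(t,n)=1$. It is classical that $\mathcal A_1(2)$ and $\mathcal A_1(3)$ are rational.
- Gritsenko [G] proved that $p_g(\mathcal A_t)>0$ outside the set $T_-$ below. Work of Gross–Popescu [GP] and others gives unirationality on $T_-$, except for $t=15,24,30,36$.
- $\mathcal A_{p^2}$ is of general type for primes $p\ge11$ [GS], improving work of O'Grady. So is $\mathcal A_p$ for $p=37,43,53,61,67$ and for primes $p>71$ [Er], improving work of Sankaran. These results persist when t is multiplied by a square.

Sankaran [S] records that nothing is known about $\kappa(\mathcal A_t)$ for $t=15,24,30,36$, and that general type had not been excluded for any prime $p\ge13$.

**Results.** Put
$$\begin{aligned}
T_-&=\{1,\dots,12,14,15,16,18,20,24,30,36\},\\
T_0&=\{13,17,19,21,22,23,25,26,27,28,32,35,40,42,48,60\},\\
T_1&=\{29,31,33,34,38,39,45,50,54,56\},\\
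R&=\{41,44,46,47,49,51,52,55,63,64,66,70,72,80,84,90\}.
\end{aligned}$$

**Theorem A.** Let $n\ge2$. Then $\mathcal A_t(n)$ is of general type, with exactly six exceptions:

- $\kappa=-\infty$ for $(t,n)=(1,2),(1,3),(2,2),(4,2)$;
- $\kappa=0$ for $(t,n)=(3,2),(6,2)$.

**Theorem B.**

1. $\mathcal A_t$ is uniruled if and only if $t\in T_-$.
2. $\kappa(\mathcal A_t)=0$ if and only if $t\in T_0$.
3. $\kappa(\mathcal A_t)=1$ for $t\in T_1$, and $\kappa(\mathcal A_t)\ge1$ for $t\in R$.
4. For every other t, in particular for every $t>90$, $\mathcal A_t$ is of general type.

**Corollary C.** The space $\mathcal A_t(n)$ is birational to a projective threefold Y with terminal singularities, $K_Y\sim0$ and $h^1(\mathcal O_Y)=h^2(\mathcal O_Y)=0$ if and only if $(t,n)=(3,2)$, $(t,n)=(6,2)$, or $n=1$ and $t\in T_0$.

To my knowledge, all cases beyond the previous results listed above are new. They include seventeen Calabi–Yau cases, the four missing uniruled cases, all the cases with $\kappa=1$, general type for arbitrary large t, and general type for the primes 59 and 71.

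I do not determine the exact value of $\kappa$ for $t\in R$, and I do not claim that the new Calabi–Yau models are smooth.

Section 3 proves the upper bounds for $\kappa$. Sections 4 and 5 give two ways of proving general type.

## 2. Notation and quoted results

Let $\Lambda$ be a lattice with an alternating form of type (1,t). Let $\Gamma_t=\mathrm{Sp}(\Lambda)$, and let $\Gamma_t(n)$ be the kernel of its action on $\Lambda/n\Lambda$. We realize $\Gamma_t$ in $\mathrm{Sp}_4(\mathbb Q)$ as in [GH2], so that $\mathcal A_t(n)=\Gamma_t(n)\backslash\mathbb H_2$. Write
$$Z=\begin{pmatrix}\tau&z\\ z&\omega\end{pmatrix},\qquad e(x)=e^{2\pi ix},\qquad q=e(\tau),\quad \zeta=e(z),\quad \xi=e(t\omega).$$
The translations in $\Gamma_t$ are by the matrices $\left(\begin{smallmatrix}N&a\\ a&c/t\end{smallmatrix}\right)$ with $N,a,c\in\mathbb Z$. We abbreviate such a matrix to $B=(N,a,c)$.

The Atkin–Lehner involutions generate a finite normal extension $\Gamma_t^*$ of $\Gamma_t$ [GH3]. They are represented by maps $Z\mapsto UZU^{T}$, which preserve the translation lattice and the positive cone. The Fricke involution exchanges q and $\xi$.

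Let $J_{k,t}$ denote the space of Jacobi **cusp** forms of weight k and index t, and let $s_k=\dim S_k(\mathrm{SL}_2(\mathbb Z))$. We use the following facts.

**(F1)** Canonical forms on a smooth projective model of $\mathcal A_t(n)$ correspond exactly to weight 3 cusp forms for $\Gamma_t(n)$ (Freitag; see [GH2, §1]).

**(F2)** The Gritsenko lift is an injection $J_{k,t}\to S_k(\Gamma_t)$ ([G], [GHS, §3]). It is given by
$$\sum c(h,r)q^h\zeta^r\ \longmapsto\ \sum_{h,l\ge1}\sum_r\ \sum_{a\mid(h,r,l)}a^{k-1}c(hl/a^2,r/a)\,q^h\zeta^r\xi^l .$$

**(F3)** By [EZ, SZ] (see [GHS, §3]),
$$\dim J_{k,t}=\sum_{j=1}^{t-1}\Big(s_{k-1+2j}-\Big\lfloor\frac{j^2}{4t}\Big\rfloor\Big)\qquad(k\ge3\text{ odd}),$$
$$\dim J_{2,t}=\Big\lceil\frac{\sigma_0(t)}2\Big\rceil-1+\sum_{j=1}^{t}\Big(s_{2+2j}-\Big\lfloor\frac{j^2}{4t}\Big\rfloor\Big),$$
where $\sigma_0(t)$ is the number of divisors of t. Subtracting the second formula from the first with $k=3$ gives
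$$p_g(\mathcal A_t)\ \ge\ d(t):=\lfloor t/4\rfloor-s_{2t+2}-\lceil\sigma_0(t)/2\rceil+1. \tag{2.1}$$
Here $d(t)=1$ on $T_0$ and $d(t)\ge2$ on $T_1\cup R$. The first formula also gives
$$\dim J_{5,t}=\dim J_{3,t}+s_{2t+2},\qquad \dim J_{7,t}=\dim J_{5,t}+s_{2t+4}. \tag{2.2}$$

**(F4)** We have $J_{2,t}\ne0$ unless $t\in T_-\cup T_0\cup T_1\cup R\cup T_3$, where
$$\begin{aligned}T_3=\{&59,62,68,69,71,75,76,78,81,87,94,95,96,98,100,104,\\&105,108,110,119,120,126,132,140,144,150,168,180\}.\end{aligned}$$
For $t>180$ this is [GHS, Proposition 3.1 and its proof]. By [SZ], $J_{2,t}\neq0$ whenever a divisor of t is the level of a weight 2 newform with root number −1. So for $t\le180$ the statement can be read off from the standard tables of newforms, or checked with (F3).

**(F5)** Let $\vartheta$ be the odd Jacobi theta function and put $\vartheta_a=\vartheta(\tau,az)$. For $a,b\ge1$, the *theta quark* $\vartheta_a\vartheta_b\vartheta_{a+b}/\eta$ is a holomorphic Jacobi form of weight 1 and index $Q=a^2+ab+b^2$, with the character of $\eta^8$. It is a cusp form if $3\nmid Q$ [CG, GSZ].

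## 3. Upper bounds

We count the zeros that the leading Fourier–Jacobi coefficient of a pluricanonical form is forced to have at torsion points. Bounding Siegel forms through their leading Fourier–Jacobi coefficient is an established idea; see [Ao] and [GH2, §3]. Here we also use the conditions imposed by all toric boundary divisors.

### 3.1. Boundary conditions

Let $G=\sum a(h,r,l)q^h\zeta^r\xi^l$ be a nonzero modular form. For a nonzero integral positive semidefinite $B=(N,a,c)$, put
$$\operatorname{ord}_B G=\min\{Nh+ar+cl:\ a(h,r,l)\ne0\}.$$

Suppose that $G\,(dZ)^m$ is a nonzero m-canonical form on a smooth projective model of $\mathcal A_t(n)$. Then G has weight 3m, and
$$\operatorname{ord}_B G\ge m/n\quad\text{for every }B. \tag{3.1}$$
To see this, take B primitive. Then nB is primitive in the translation lattice of $\Gamma_t(n)$, and its ray defines a boundary divisor in a chart of a suitable toroidal compactification. Along this divisor G has order $n\operatorname{ord}_BG$, and dZ has a simple pole. The chart maps meromorphically to the smooth model, so the pulled-back form is regular. This gives (3.1).

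Now form the norm
$$\tilde G=\prod_{\gamma\in\Gamma_t(n)\backslash\Gamma_t^*}G|\gamma .$$
Every factor satisfies (3.1), because $\Gamma_t(n)$ is normal in $\Gamma_t$ and the Atkin–Lehner maps permute the matrices B. Let k be the weight of $\tilde G$, and put
$$\mu=\frac{k}{3n},\qquad b=\operatorname{ord}_{(0,0,1)}\tilde G=\operatorname{ord}_{(1,0,0)}\tilde G,\qquad \delta=b-\mu,\qquad M=tb.$$
Then $\operatorname{ord}_B\tilde G\ge\mu$ for all B. In particular $\delta\ge0$ and $b>0$.

Let $\varphi=\sum c(h,r)q^h\zeta^r$ be the coefficient of $\xi^b$ in $\tilde G$. It is a nonzero Jacobi form of weight k and index M, and it is the product of the leading coefficients of the factors. Therefore:

> (∗) If $\delta=0$, the coefficient $G_{m/n}(\tau,z)$ of $\xi^{m/n}$ in G is a holomorphic factor of $\varphi$.

For $x\in\mathbb Q$, and for $a/N$ in lowest terms, define
$$o(x)=\min\{h+rx+Mx^2:\ c(h,r)\neq0\},\qquad u(a/N)=N\,o(a/N).$$
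The function o is even and has period 1. Let $\rho_N(j)\in\{1,\dots,N\}$ be the residue of j modulo N, and abbreviate $\rho_N=\rho_N(t)$.

**Lemma 1.** We have
$$u(0)\ge b,\qquad u(a/N)\ge \frac{\rho_N(ta^2)}N\,b-\delta .$$
If $4\nmid t$, then moreover $u(1/2)\ge\rho_2b/2$.

*Proof.* For the first bound take $B=(1,0,0)$. For the second take $B=(N,a,c)$ with $c=\lceil ta^2/N\rceil$. This gives $u(a/N)\ge\mu-b(c-ta^2/N)$, and $c-ta^2/N=1-\rho_N(ta^2)/N$.

For odd t, the matrix $U=\left(\begin{smallmatrix}2&t\\1&(t+1)/2\end{smallmatrix}\right)$ defines an element of $\Gamma_t$ taking $(1,0,0)$ to $(4,2,t)$. For $t\equiv2\pmod4$, the Atkin–Lehner matrix $U=2^{-1/2}\left(\begin{smallmatrix}2&t\\1&1+t/2\end{smallmatrix}\right)$ takes $(1,0,0)$ to $(2,1,t/2)$. So $\tilde G$ has order b at these matrices, which is the last claim. ∎

### 3.2. Zeros at torsion points

For $X=(x,y)\in\mathbb Q^2$ put
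$$\varphi_X(\tau,w)=e\big(M(x^2\tau+2xw)\big)\,\varphi(\tau,w+x\tau+y).$$
Up to roots of unity, $\varphi_X$ depends only on X modulo $\mathbb Z^2$, and $\varphi_X|_{k,M}\gamma=\varphi_{X\gamma}$ for $\gamma\in \mathrm{SL}_2(\mathbb Z)$ [EZ, §1]. Hence the vanishing order of $\varphi_X$ along $w=0$ depends only on the order N of X in $(\mathbb Q/\mathbb Z)^2$. Call it $\nu_N$.

Let $n_N$ be the number of points of exact order N, so that $n_1,\dots,n_7=1,3,8,12,24,24,48$. Whenever $\varphi(\tau,\cdot)\not\equiv0$, it has exactly 2M zeros on $\mathbb C/(\mathbb Z\tau+\mathbb Z)$. Thus
$$2tb\ \ge\ \sum_N n_N\nu_N. \tag{3.2}$$

**Lemma 2.** Summing over the points $(x,y)$ of exact order N, we have
$$k+\nu_N\ge\frac{12}{n_N}\sum_{(x,y)} o(x).$$
If equality holds for some N, then $\varphi(\tau_0,\cdot)\not\equiv0$ for every $\tau_0$ in the upper half-plane.

*Proof.* Let $g_X(\tau)$ be the coefficient of $w^{\nu_N}$ in $\varphi_X$. Its q-order is at least $o(x)$. The product of the $g_X$ is a nonzero modular form for $\mathrm{SL}_2(\mathbb Z)$, with a character, of weight $n_N(k+\nu_N)$. The valence formula gives the inequality. In the case of equality, no $g_X$ vanishes anywhere in the upper half-plane. ∎

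Explicitly, Lemma 2 says:
$$\begin{aligned}
k+\nu_1&\ge12u(0),\\
k+\nu_2&\ge4u(0)+4u(\tfrac12),\\
k+\nu_3&\ge3u(0)+3u(\tfrac13),\\
k+\nu_4&\ge2u(0)+u(\tfrac12)+2u(\tfrac14),\\
k+\nu_5&\ge2u(0)+u(\tfrac15)+u(\tfrac25),\\
k+\nu_6&\ge u(0)+u(\tfrac12)+u(\tfrac13)+u(\tfrac16),\\
2(k+\nu_7)&\ge3u(0)+u(\tfrac17)+u(\tfrac27)+u(\tfrac37).
\end{aligned} \tag{3.3}$$

**Proposition 3.** For every $m\ge1$:

1. $P_m=0$ if $n=1$ and $t\in T_-$, or if $(t,n)=(1,2),(1,3),(2,2),(4,2)$.
2. $P_m\le1$ if $n=1$ and $t\in T_0$, or if $(t,n)=(3,2),(6,2)$.

*Proof.* Suppose that a nonzero G as above exists.

Let $n=1$, so that $k=3b-3\delta$. Write $[\,\cdot\,]$ for the indicator of a condition. The first two bounds of Lemma 1, substituted into (3.3), give
$$\nu_1\ge9b+3\delta,\qquad \nu_2\ge(1+2\rho_2)b-\delta,\qquad \nu_3\ge\rho_3b,$$
$$\nu_4\ge\lfloor\rho_4/2\rfloor b,\qquad \nu_5\ge[5\mid t]\,b+\delta,\qquad \nu_6\ge[6\mid t]\,b.$$
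For $\nu_5$ we used $\rho_5(t)+\rho_5(4t)=5+5[5\mid t]$. By (3.2),
$$\big(t-f(t)\big)\,b\ \ge\ 12\,\delta\ \ge\ 0, \tag{3.4}$$
where
$$f(t)=6+3\rho_2+4\rho_3+6\lfloor\rho_4/2\rfloor+12[5\mid t]+12[6\mid t].$$
The values of f are as follows.

| t mod 12 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 0 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
| f(t), if 5 ∤ t | 13 | 26 | 27 | 28 | 17 | 42 | 19 | 32 | 21 | 22 | 23 | 48 |

If 5 divides t, add 12. Hence $t<f(t)$ exactly on $T_-$, where (3.4) is impossible, and $t=f(t)$ exactly on $T_0$.

Let $n=2$, so that $k=6b-6\delta$. Then $\nu_1\ge6(b+\delta)$, and for even t also $\nu_2\ge2(b+\delta)$. Thus (3.2) is impossible for $t=1,2,4$, and it forces equality for $t=3,6$.

For $(t,n)=(1,3)$ we have $k\le9b$. Hence $\nu_1\ge3b$, contradicting (3.2). This proves (1).

In the cases of (2), we have found that $\delta=0$, that Lemma 2 is an equality for $N=1$, and that torsion points account for all 2M zeros. Fix $\tau_0$ and a non-torsion point $z_0$. Then $\varphi(\tau_0,z_0)\ne0$, so $G_{m/n}(\tau_0,z_0)\ne0$ by (∗). This holds for every nonzero G. The linear functional $G\mapsto G_{m/n}(\tau_0,z_0)$ is therefore injective on m-canonical forms. ∎

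### 3.3. Kodaira dimension one

**Lemma 4.** Let $a'/N'<a''/N''$ be Farey neighbours, and put $a=a'+a''$ and $N=N'+N''$. Then
$$u(a/N)\ \ge\ u(a'/N')+u(a''/N'')+\nu_N-\frac{M}{NN'N''}.$$

*Proof.* Put $H(a/N)=\min(Nh+ar)=u(a/N)-Ma^2/N$, the minimum being over the support of $\varphi$. The exponents attaining it lie in a segment $(h_0-ja,\ r_0+jN)$, $0\le j\le s$, whose two ends belong to the support.

Up to a monomial, the lowest q-coefficient of $\varphi(\tau,w+a\tau/N)$ is thus a polynomial of degree s in $e(Nw)$. It vanishes to order at least $\nu_N$ at $w=0$, so $s\ge\nu_N$.

Evaluate $N'h+a'r$ at $j=s$ and $N''h+a''r$ at $j=0$. Since $N'a-a'N=1$, this gives
$$H(a'/N')+H(a''/N'')\le H(a/N)-s.$$
Finally, $a'^2/N'+a''^2/N''-a^2/N=1/(NN'N'')$. ∎

**Proposition 5.** If $t\in T_1$, then $P_m(\mathcal A_t)\le2tm$ for all m.

*Proof.* Here $k=3b-3\delta$. We insert Lemma 4 into (3.3), so that $\nu_N$ cancels, and then apply Lemma 1.

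*Case $t=29,33,34,38,39,45,50,54$.* Each of these values satisfies $4\nmid t$ and $15\rho_2+10\rho_3+6\rho_5=t+30$. Take $N=5$, with $\frac25$ the mediant of $\frac13$ and $\frac12$:
$$k+\tfrac M{30}\ \ge\ 2u(0)+u(\tfrac12)+u(\tfrac13)+u(\tfrac15)\ \ge\ 3b+\tfrac M{30}-2\delta .$$

*Case $t=31$.* Take $N=5$, with $\frac15$ the mediant of $\frac01$ and $\frac14$:
$$k+\tfrac M{20}\ \ge\ 3u(0)+u(\tfrac14)+u(\tfrac25)\ \ge\ (3+\tfrac34+\tfrac45)b-2\delta\ =\ 3b+\tfrac M{20}-2\delta .$$

*Case $t=56$.* Take $N=7$, with $\frac27$ the mediant of $\frac14,\frac13$ and $\frac37$ the mediant of $\frac25,\frac12$:
$$\begin{aligned}2k+\tfrac M{84}+\tfrac M{70}&\ge3u(0)+u(\tfrac17)+u(\tfrac14)+u(\tfrac12)+u(\tfrac13)+u(\tfrac25)\\&\ge(6+\tfrac23+\tfrac45)b-5\delta\ =\ 6b+\tfrac M{84}+\tfrac M{70}-5\delta .\end{aligned}$$

In each case we conclude that $\delta=0$ and that every inequality used is an equality. By Lemma 2 and (∗), $G_m(\tau_0,\cdot)\not\equiv0$ for a fixed $\tau_0$. So $G\mapsto G_m(\tau_0,\cdot)$ embeds the m-canonical forms into the sections of a line bundle of degree 2tm on an elliptic curve. ∎

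## 4. A low weight cusp form suffices

The next result is the low weight cusp form trick of Gritsenko, Hulek and Sankaran. We show that for these groups the branch divisors and quotient singularities impose no further conditions.

**Proposition 6.** If $S_k(\Gamma_t)\ne0$ for some $k<3n$, then $\mathcal A_t(n)$ is of general type.

Fix $0\neq F\in S_k(\Gamma_t)$ and put $\Gamma=\Gamma_t(n)$. Choose a projective toroidal compactification defined by smooth fans [AMRT]. Locally it is $W/H$, where W is a smooth germ and H is a finite group acting faithfully. For $n\ge3$ the group $\Gamma$ is neat, so H is trivial. For $n\le2$ we have $-1\in\Gamma$.

For $g\in H$, choose coordinates on W with $g^*x_i=e(a_i)x_i$ and $0\le a_i<1$. The *age* of g is $a_1+a_2+a_3$.

**Lemma 7.** Let $n\le2$, and let $1\ne g\in H$ have age less than 1. After reordering,
$$(a_1,a_2,a_3)\equiv(0,1/j,2/j)\pmod 1,\qquad j\in\{2,4,6\}.$$
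The mirror $x_2=0$ of the reflection $g^{j/2}$ is not contained in the boundary.

*Proof.* **Interior points.** A lift of g to $\Gamma$ has eigenvalues $\alpha,\beta,\bar\alpha,\bar\beta$, and the tangent eigenvalues are $\alpha^2=e(a)$, $\beta^2=e(a')$ and $\alpha\beta=e(c)$, with $a,a',c\in[0,1)$. We have $a+a'<1$ and $2c\equiv a+a'\pmod 1$, so $c\ge(a+a')/2$. Hence $a+a'<2/3$.

Suppose the characteristic polynomial is irreducible. Up to exchanging a and $a'$, the triple $(a,a',c)$ is then

- $(\frac15,\frac25,\frac45)$ for $\Phi_5$ and $\Phi_{10}$;
- $(\frac14,\frac14,\frac34)$ for $\Phi_8$;
- $(\frac16,\frac16,\frac23)$ for $\Phi_{12}$.

All of these have age at least 1.

Otherwise $a,a'\in\{0,\frac13,\frac12,\frac23\}$, so one of them is 0. Changing the sign of the lift, we may assume $\alpha=1$. The tangent eigenvalues are $1,\beta,\beta^2$, with $\beta$ of order 2, 3, 4 or 6. The age is less than 1 only for $\beta=e(1/j)$ with $j=2,4,6$.

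**Points over a one-dimensional cusp.** Let $\ell\subset\Lambda_{\mathbb Q}$ be the corresponding line. The chart is obtained by dividing by the transvections in $\Gamma$ along $\ell$. In adapted coordinates it has parameters $\tau$, z and a boundary parameter.

Choose the lift of g to act trivially on $\ell$. It acts on $\ell^\perp/\ell$ with finite order $j\in\{1,2,3,4,6\}$. The differential of g is triangular, with eigenvalues $\beta^2,\beta,\lambda$. Here $\beta$ has order j, and $\lambda$ is the eigenvalue normal to the boundary.

The element $g^j$ acts on z by a translation and has a fixed point. It is therefore a transvection along $\ell$, and is trivial on the chart. Thus $\lambda^j=1$ and $j\neq1$. Age less than 1 now excludes $j=3$, forces $\beta=e(1/j)$, and forces $\lambda=1$ if $j=2$ or 4.

If $j=6$, the characteristic polynomial is $(x-1)^2\Phi_6(x)$, so $n=1$. Since $\Phi_6(1)=1$, the lattice splits accordingly as $\Lambda_1\perp\Lambda_2$. The restriction of g to $\Lambda_1$, extended by the identity, is a transvection in $\Gamma_t$ along $\ell$. After removing it, g acts only on $\Lambda_2$. Its fixed point then has $z=0$, and $\lambda=1$.

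In all cases $\lambda=1$, so the mirror is not the boundary divisor.

**Points over a zero-dimensional cusp** (compare [Er, §6]). The group H embeds in $\mathrm{GL}_2(\mathbb Q)/\pm1$ and acts on the translation lattice L by the symmetric square. So g has order 2 or 3.

In order 3, its eigenvalues on L are $1,e(\frac13),e(\frac23)$. The smooth cone it stabilizes is therefore either a ray or a three-dimensional cone whose rays are permuted cyclically. In both cases $e(\frac13)$ and $e(\frac23)$ occur as tangent eigenvalues, so the age is at least 1.

In order 2, age less than 1 means that g is a reflection. If its mirror were the toric divisor of a ray generated by v, then g would fix v and act trivially on $L/\mathbb Zv$. Having finite order, it would be trivial on L, a contradiction. ∎

**Lemma 8.** Let $n\le2$. Then F vanishes to order at least $6n-k>3n$ along every divisor of $\mathbb H_2$ fixed pointwise by an element of $\Gamma\setminus\{\pm1\}$.

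*Proof.* By the eigenvalue calculation above, the element is an involution $\sigma$, and its eigenspaces $V_1,V_2$ are orthogonal symplectic planes. Put $\Lambda_1=\Lambda\cap V_1$.

The projector $(1+\sigma)/2$ maps $\Lambda$ into $\frac12\Lambda_1$, and into $\Lambda_1$ if $n=2$. Hence the principal congruence subgroup of level $2/n$ in $\mathrm{SL}(\Lambda_1)$, extended by the identity on $V_2$, lies in $\Gamma_t$.

In rational coordinates adapted to $V_1\perp V_2$, the divisor is $z=0$. Write $F=z^\nu F_\nu(\tau,\omega)+\cdots$ with $F_\nu\ne0$. For general $\omega$, the function $F_\nu(\cdot,\omega)$ is a nonzero cusp form of weight $k+\nu$ for that congruence subgroup. Such a form has weight at least 12 in level 1 and at least 6 in level 2. ∎

*Proof of Proposition 6.* Put $m=ns$. For $F'\in M_{(3n-k)s}(\Gamma)$ consider
$$\Omega=F^sF'\,(dZ)^m.$$
For sufficiently divisible s, these forms span a space whose dimension grows like $s^3$. It suffices to show that each $\Omega$ is regular on a resolution of the toroidal compactification.

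At every cusp, the translation lattice of $\Gamma$ is n times that of $\Gamma_t$. So F vanishes to order at least n along each boundary divisor of W. Hence $\Omega=v\,(dx_1\wedge dx_2\wedge dx_3)^m$ with v holomorphic on W.

We now use the Reid–Tai argument [T]. Let E be a prime divisor on the resolution. Near a general point of E, the cover induced by $W\to W/H$ is $y\mapsto y^d$. If $d=1$, then $\Omega$ is regular along E.

Otherwise let $g\in H$ be the generator of inertia with $g^*y=e(1/d)y$, and take eigencoordinates $x_i$ for g. Then $\operatorname{ord}_yx_i\equiv da_i\pmod d$, so $\operatorname{ord}_yx_i\ge da_i$. The form $\bigwedge dx_i/x_i$ has at most a simple pole. Therefore
$$d(\operatorname{ord}_E\Omega+m)=\operatorname{ord}_y\Omega+m\ \ge\ \operatorname{ord}_yv+md\cdot\operatorname{age}(g).$$
If the age is at least 1, we are done.

If not, Lemmas 7 and 8 show that $x_2^{3m}$ divides v. The right side is then at least $md(\operatorname{age}(g)+3/j)$. For $j=2,4,6$ the age is $\frac12,\frac34,\frac12$ respectively, so this is at least md. Thus $\operatorname{ord}_E\Omega\ge0$. ∎

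## 5. General type without a weight 2 form

**Proposition 9.** For $t\in T_3$, the canonical map of $\mathcal A_t$ has three-dimensional image.

### 5.1. A criterion for algebraic independence

Let $\phi$ be a product of three theta quarks whose indices sum to t, with at least one index prime to 3. Then $\phi\in J_{3,t}$ by (F5).

To the quark with parameters $(a,b)$ attach the Laurent polynomial
$$m(\zeta)=\sum_{d=a,\,b,\,a+b}(\zeta^d+\zeta^{-d}).$$
Let $m_1,m_2,m_3$ belong to the three quarks, and put
$$P_j=6+\sum_im_i(\zeta^j),\qquad P=P_1,\qquad S=\prod_i\big(2+m_i(\zeta)\big),$$
$$C=\tfrac16(P^3-3PP_2+2P_3)-P_2-4S. \tag{5.1}$$
Let $\zeta_0$ be a primitive N-th root of unity, and let $\nu$ count the multiples of N among the nine numbers d. Call $(\nu,P(\zeta_0),C(\zeta_0))$ the *vector* of $\phi$.

**Lemma 10.** If four such products have affinely independent vectors, their lifts satisfy no nonzero homogeneous polynomial relation.

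*Proof.* Write $\phi=\sum c_h(\zeta)q^h$. By the triple product formula,
$$\phi=q\,c_1(\zeta)\prod_{h\ge1}\prod_x(1-q^hx),\qquad c_1=\prod_d(\zeta^{d/2}-\zeta^{-d/2}),$$
where x runs over the eighteen monomials $\zeta^{\pm d}$ and six copies of 1. The power sums of these x are the $P_j$. If $e_i$ are their elementary symmetric functions, then
$$c_2/c_1=-e_1,\qquad c_3/c_1=e_2-e_1,\qquad c_4/c_1=-e_3+e_1^2-e_1.$$
Also $c_1(\zeta^2)/c_1(\zeta)=S$.

The lift F is symmetric in q and $\xi$. Put $\sigma=q+\xi$ and $\pi=q\xi$. By (F2),
$$F/\pi=c_1+c_2\sigma+\big(c_4+4c_1(\zeta^2)-2c_3\big)\pi+\cdots=c_1\big(1-P\sigma+(P-C)\pi+\cdots\big),$$
where the omitted terms have degree at least 2 in $\sigma,\pi$.

Suppose the four lifts $F_i$ satisfy a homogeneous relation, and take one of minimal degree. Its gradient shows that the determinant with rows $(1,\partial_\zeta,\partial_\sigma,\partial_\pi)(F_i/\pi)$ vanishes identically.

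Set $\sigma=\pi=0$ and divide each row by its $c_1$. The rows become $(1,\ c_1'/c_1,\ -P,\ P-C)$. The residue of this determinant at $\zeta_0$ is $\pm\det(1,\nu,P(\zeta_0),C(\zeta_0))$, which is nonzero by hypothesis. This is a contradiction. ∎

### 5.2. Proof of Proposition 9

By (F1), it suffices to give four products as in Lemma 10 for each $t\in T_3$. We specify a quark by its index Q. Each Q used below has exactly one representation $a^2+ab+b^2$ with $0<a\le b$. We check affine independence modulo a prime.

**The values $t\ne96,140$.** Take $\zeta_0=e(j/7)$, where $w\equiv j^2\pmod 7$ is given in the last table below. Reduce modulo 13 by $e(\frac17)+e(-\frac17)\mapsto7$.

Up to permutation and sign, a nonzero triple $(a,b,-a-b)$ modulo 7 is determined by Q modulo 7. So the data of a quark depend only on its *type* $r=wQ\bmod7$:

| r | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
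| $m(\zeta_0)$ | 12 | 3 | 9 | 9 | 5 | 0 | 1 |
| $m(\zeta_0^2)$ | 12 | 5 | 3 | 0 | 9 | 1 | 9 |
| $m(\zeta_0^3)$ | 12 | 9 | 5 | 1 | 3 | 9 | 0 |
| contribution to ν | 0 | 1 | 1 | 0 | 1 | 0 | 0 |

Formula (5.1) gives the following vectors for triples of types.

| Pattern | first | second | third | fourth |
|---|---|---|---|---|
| I | 035: (0,1,10) | 366: (0,4,0) | 001 or 233: (1,7,1) | 026: (1,2,12) |
| II | 005: (0,4,5) | 066: (0,7,6) | 023: (1,10,11) | 255: (1,2,8), or 345: (1,7,6) |
| III | 000: (0,3,7) | 016: (1,9,5) | 025: (1,1,9) | 115: (2,12,6), or 223: (2,7,4) |

Each pattern is affinely independent over $\mathbb F_{13}$:

- In I, the differences within the planes $\nu=0$ and $\nu=1$ are (3,3) and (5,2), which are not proportional.
- In II, they are (3,1) and either (8,3) or (3,5), again not proportional.
- In III, the first three vectors span the plane $C=6P+\nu+2$, which contains neither choice of fourth vector.

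The following products realize these patterns.

| t | pattern | w | first | second | third | fourth |
|---|---|---|---|---|---|---|
| 71 | I | 1 | 7,3,61 | 31,13,27 | 7,21,43 | 7,37,27 |
| 78 | I | 1 | 7,52,19 | 52,13,13 | 7,28,43 | 28,37,13 |
| 81 | I | 2 | 7,61,13 | 19,31,31 | 7,7,67 | 7,43,31 |
| 95 | I | 2 | 7,61,27 | 61,3,31 | 7,21,67 | 49,43,3 |
| 100 | I | 4 | 49,48,3 | 76,12,12 | 39,13,48 | 21,67,12 |
| 120 | I | 1 | 7,52,61 | 31,13,76 | 28,49,43 | 7,37,76 |
| 144 | I | 2 | 7,61,76 | 61,31,52 | 28,49,67 | 49,43,52 |
| 59 | II | 4 | 7,49,3 | 21,19,19 | 7,39,13 | 13,43,3 |
| 62 | II | 2 | 7,7,48 | 28,3,31 | 7,43,12 | 12,37,13 |
| 68 | II | 1 | 7,49,12 | 7,13,48 | 28,37,3 | 37,12,19 |
| 69 | II | 2 | 7,49,13 | 7,31,31 | 7,43,19 | 43,13,13 |
| 75 | II | 1 | 7,7,61 | 49,13,13 | 7,37,31 | 37,19,19 |
| 76 | II | 2 | 7,21,48 | 21,3,52 | 21,43,12 | 12,37,27 |
| 87 | II | 4 | 7,28,52 | 49,19,19 | 7,67,13 | 13,43,31 |
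| 94 | II | 4 | 21,21,52 | 21,12,61 | 7,39,48 | 48,43,3 |
| 104 | II | 2 | 7,49,48 | 49,3,52 | 49,43,12 | 43,13,48 |
| 108 | II | 4 | 7,49,52 | 28,19,61 | 28,67,13 | 13,43,52 |
| 110 | II | 1 | 49,49,12 | 49,13,48 | 28,79,3 | 79,12,19 |
| 132 | II | 2 | 7,49,76 | 28,52,52 | 28,43,61 | 43,13,76 |
| 150 | II | 4 | 49,49,52 | 28,61,61 | 7,67,76 | 76,43,31 |
| 180 | II | 1 | 7,49,124 | 28,76,76 | 49,79,52 | 37,19,124 |
| 98 | III | 1 | 21,28,49 | 7,43,48 | 49,37,12 | 43,43,12 |
| 105 | III | 1 | 7,49,49 | 49,43,13 | 49,37,19 | 43,43,19 |
| 119 | III | 1 | 21,49,49 | 49,43,27 | 21,79,19 | 43,57,19 |
| 126 | III | 1 | 28,49,49 | 7,43,76 | 28,79,19 | 37,37,52 |
| 168 | III | 1 | 7,49,112 | 49,43,76 | 28,79,61 | 37,79,52 |

**The values $t=96,140$.** Take $\zeta_0=e(1/9)$ and reduce modulo 17 by $\zeta_0+\zeta_0^{-1}\mapsto7$. The triples $(m(\zeta_0),m(\zeta_0^2),m(\zeta_0^3))$ are:

| Q | 7, 52, 79 | 13, 31, 49, 76 | 19, 28, 37 | 12 | 27 | 48 |
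|---|---|---|---|---|---|---|
| values | (2,9,0) | (3,2,0) | (9,3,0) | (6,1,14) | (14,14,6) | (1,10,14) |

For $t=96$, the products (19,28,49), (7,37,52), (13,31,52) have the non-collinear vectors (0,10,5), (0,2,16), (0,14,15). The product (7,28,61) has $\nu=1$, so it lies off their plane.

For $t=140$, the products (12,52,76), (13,48,79), (27,37,76) have the non-collinear vectors (0,0,6), (0,12,13), (0,15,13). The product (3,61,76) has $\nu=1$. ∎

## 6. Proofs of the main results

*Proof of Theorem B.* Proposition 3 gives $\kappa=-\infty$ on $T_-$. For threefolds this is equivalent to uniruledness, by the minimal model program and abundance [K].

Proposition 3 and (2.1) give $\kappa=0$ and $p_g=1$ on $T_0$. On $T_1\cup R$, (2.1) gives $p_g\ge2$ and hence $\kappa\ge1$. Proposition 5 gives $\kappa\le1$ on $T_1$.

For $t\in T_3$, Proposition 9 gives general type. For all remaining t there is a weight 2 cusp form by (F4) and (F2), so Proposition 6 applies. ∎

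*Proof of Theorem A.* By (2.2), $\Gamma_t$ has a cusp form of weight 5 for $t=5$ and $t\ge7$, and one of weight 7 for $t=4,6$. For $t=1,2,3$, the forms $\Delta_5^2,\Delta_2^4,\Delta_1^6$ of [GH1] are cusp forms with trivial character, of weights 10, 8, 6.

Proposition 6 therefore gives general type for $n\ge4$, for $n=3$ with $t\ge2$, and for $n=2$ with $t\notin\{1,2,3,4,6\}$. By Proposition 3, it remains to show that $p_g\ge1$ for $(3,2)$ and $(6,2)$.

For $(3,2)$ the required form is $\Delta_1^3$ [GH1, Lemma 2.1].

For $(6,2)$, the lift of $\eta^3\vartheta_1^2\vartheta_2$ is a weight 3 cusp form for $\Gamma_6$ with a character of order 2 [GH2, Theorem 1.4]. The abelianization of $\Gamma_6$ is $\mathbb Z/6\times\mathbb Z/12$ [GH2, Theorem 2.1], so there are exactly three characters of order 2.

The actions on the radical of $\Lambda/2\Lambda$ and on the quotient by that radical give a surjection $\Gamma_6\to \mathrm{SL}_2(\mathbb F_2)^2$. This supplies three characters of order 2, so all three are trivial on $\Gamma_6(2)$. The lift is thus a weight 3 cusp form for $\Gamma_6(2)$, and (F1) applies. ∎

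*Proof of Corollary C.* A threefold Y as in the statement has $\kappa=0$, so only the listed cases can occur.

In each listed case $\kappa=0$ and $p_g=1$. By [K] there is a projective terminal minimal model Y with $K_Y$ torsion. Since $p_g=1$, we have $K_Y\sim0$. Smooth models of Siegel threefolds have irregularity zero (Freitag; see [GH1, proof of Theorem 2.7]). Terminal singularities are rational, so $h^1(\mathcal O_Y)=0$. Serre duality gives $h^2(\mathcal O_Y)=0$. ∎
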